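\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Que}[The]{Question}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{On typical minimizing measures on surfaces of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mather measure, devil's staircase, geodesic lamination, stable norm, Hausdorff dimension}
\subjclass[2020]{37J51, 37E35, 53C22}

\begin{document}

\begin{abstract}
We classify the minimizing measures that are typical, for Lebesgue measure on cohomology, for an arbitrary Tonelli Lagrangian on a closed orientable surface of genus $g\ge2$. Outside a set of classes of Hausdorff dimension at most $2g-1/3$, every ergodic minimizing measure is periodic or lives on a Denjoy minimal set in a subsurface of genus one. Neither hyperbolicity nor genericity is assumed. Thus interval exchange dynamics of higher genus never occupies a set of classes of positive measure, and the gradient of Mather's $\alpha$-function is always a singular map. On the torus, by contrast, the gradient need not be singular.
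\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Mather's theory attaches to a Tonelli Lagrangian a family of invariant measures, indexed by the cohomology classes $c$ of the configuration space. Their rotation vectors are the subgradients of one convex function $\alpha(c)$. On the two-torus the dynamics of these measures is classical: it is periodic, or it is modelled on an irrational rotation \cite{Ban}. On a surface of higher genus it may be modelled on an interval exchange with many independent frequencies. We ask which of these behaviours is seen when $c$ is chosen at random.

\subsection{Devil's staircases, laminations and the question of typical frequencies}

\subsubsection{The staircase of a twist map}
For a twist map, $D\alpha$ is a monotone function of one variable, usually with a plateau at each rational value. Aubry \cite{Aub82,Aub92} conjectured that the plateaus have full measure when the minimizing orbits are uniformly hyperbolic. Shi and Xue \cite{SX} proved this and showed that the remaining set has Hausdorff dimension zero. They also showed that the conclusion fails when KAM circles exist for a set of rotation numbers of positive measure. So in genus one, irrational motion can have positive probability.

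\subsubsection{Laminations in higher genus}
Let $M$ be a closed connected orientable surface of genus $g\ge2$. By Mather's graph theorem \cite{Mat91}, the support of a minimizing measure projects to an oriented lamination of $M$. The rotation vector can have up to $2g$ rationally independent coordinates. Massart \cite{Mas97} described the stable norm at rational directions. For hyperbolic metrics, McShane and Rivin \cite{MR} studied the flatness of the stable ball of a punctured torus, and Thurston \cite{Thu} showed that the lamination in his stretch problem is almost always a closed curve. These last two results rest on negative curvature.

\subsubsection{Ma\~n\'e's conjecture and its counterpart in measure}
Ma\~n\'e \cite{Man} conjectured that, for a generic Lagrangian, the classes whose Mather set is a periodic orbit contain an open dense set. Massart proved this on surfaces \cite{Mas03,Mas11}. Contreras \cite{Con} proved that on surfaces the Ma\~n\'e set of a fixed class is a hyperbolic periodic orbit for a $C^2$ generic potential. These topological statements say nothing about measure, as KAM theory shows on the torus. The measure-theoretic results of ergodic optimization \cite{GSZ,HKL} assume hyperbolic dynamics and allow the observable to be perturbed. To our knowledge the following question has remained open.

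\begin{Que}\label{Q}
Is there a KAM phenomenon of higher genus? That is, can a Tonelli Lagrangian on a surface have, for a set of classes of positive Lebesgue measure, a minimizing measure with three or more rationally independent frequencies?
\end{Que}

The results of Forni \cite{For} and Marmi, Moussa and Yoccoz \cite{MMY} suggest a negative answer, since they find obstructions to the smooth persistence of interval exchanges of higher genus. But they concern smooth conjugacies and almost every interval exchange. Question \ref{Q} allows Cantor laminations and arbitrary arithmetic.

\subsubsection{Origin of the method}
We take from \cite{SX} the plan of the proof. One concatenates pieces of minimizers into closed curves to show that the dual function $\beta$ is flat, and then plays this flatness against rational approximation. In \cite{SX}, following Aubry and Klempnauer--Schr\"oder \cite{KS}, hyperbolicity makes each junction exponentially cheap. Here a junction has only a quadratic cost. We make up for this by using few junctions and by using the high rank of the homology lattice.

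Quadratic closing costs combined with the pigeonhole principle appear in \cite{BIK,Mas09}, and chains with a small sum of squared jumps appear in \cite{Mat03}. The choice of scales in Lemma \ref{lem:scales} is a device of Davenport and Schmidt \cite{DS}.

\subsection{The main theorems}
Throughout, $M$ is a closed connected orientable surface of genus $g\ge2$ and $L:TM\to\R$ is a $C^2$ Tonelli Lagrangian.

\begin{defn}
An ergodic minimizing measure is \emph{periodic} if it is carried by a fixed point or a closed orbit. It is \emph{toral} if it is not periodic and its support projects to a minimal set $\Lambda$ in the interior of a compact connected subsurface $\Sigma$ of genus one, each of whose boundary circles separates $M$.
\end{defn}

In the toral case, capping the boundary of $\Sigma$ with discs gives a torus, on which $\Lambda$ is a Denjoy minimal set. Its return map to a closed transversal is semiconjugate to an irrational rotation \cite{ABZ}.

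Let $\mathcal E\subset H^1(M,\R)\cong\R^{2g}$ be the set of classes $c$ at which $\alpha$ is not differentiable, or for which some ergodic $c$-minimizing measure is neither periodic nor toral.

\begin{The}\label{ThmMain}
For every $L$, the set $\mathcal E$ has Lebesgue measure zero. For $c\notin\mathcal E$, the vector $D\alpha(c)$ lies in a plane spanned by two integral classes. In particular, the answer to Question \ref{Q} is no.
\end{The}

\begin{The}\label{ThmDim}
The set $\mathcal E$ has Hausdorff dimension at most $2g-\frac13$.
\end{The}

In one variable, a staircase is complete when $D\alpha$ gains all its variation on a null set. In several variables, the volume gained by $D\alpha$ on a set $A$ is the Monge--Amp\`ere measure of $A$, that is, the Lebesgue measure of the set $\partial\alpha(A)$ of subgradients. In this sense the staircase is always complete in higher genus.

\begin{The}\label{ThmSing}
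For every $L$, the Monge--Amp\`ere measure of $\alpha$ is carried by $\mathcal E$, hence is singular. The Hessian $D^2\alpha$ has rank at most two almost everywhere.
\end{The}

For a Riemannian metric and $L=\frac12|v|^2$, we have $\alpha(c)=\frac12\|c\|_*^2$, where $\|\cdot\|_*$ is the dual stable norm. Its unit sphere $S^*$ has dimension $2g-1$.

\begin{The}\label{ThmStable}
For every $C^3$ Riemannian metric on $M$, the set $\mathcal E\cap S^*$ has Hausdorff dimension at most $2g-\frac43$. At almost every point, $S^*$ has at most one nonzero principal curvature.
\end{The}

Section \ref{sec:pre} recalls what we need about minimizers and surface flows. Section \ref{sec:proof} contains the proofs. Section \ref{sec:limits} states what the theorems leave undecided. An appendix proves a lemma on convex functions.

\section{Preliminaries}\label{sec:pre}
We fix an auxiliary Riemannian metric on $M$. We give $H_1(M,\R)$ a Euclidean norm in which some integral basis is orthonormal, and $H^1(M,\R)$ the dual norm. The intersection number of $a,b\in H_1(M,\R)$ is written $a\cdot b$.

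\subsection{The variational theory}
Let $\mu$ be a compactly supported probability measure invariant under the Euler--Lagrange flow. Its rotation vector $\rho(\mu)\in H_1(M,\R)$ is defined by $\langle[\eta],\rho(\mu)\rangle=\int\eta\,d\mu$ for closed $1$-forms $\eta$. Put
\[
\alpha(c)=\max_\mu\Big(\langle c,\rho(\mu)\rangle-\int L\,d\mu\Big),\qquad
\beta(a)=\sup_c\big(\langle c,a\rangle-\alpha(c)\big).
\]
The measures that attain the maximum are called \emph{$c$-minimizing}. The closure of the union of their supports is the \emph{Mather set} of $c$.

\begin{Pro}[\cite{Mat91,Fat}]\label{pro:mather}
Let $\eta$ be a smooth closed form in the class $c$.
\begin{enumerate}
\item The function $\alpha$ is finite and convex. If $\mu$ is $c$-minimizing, then $\rho(\mu)$ is a subgradient of $\alpha$ at $c$.
\item The Mather set is compact, and every invariant probability measure on it is $c$-minimizing. Its projection to $M$ is injective, with Lipschitz inverse.
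\item There is a Lipschitz function $u$ on $M$ such that every piecewise $C^1$ curve $\sigma:[s_0,s_1]\to M$ satisfies
\[
A_c(\sigma):=\int_{s_0}^{s_1}\big(L(\sigma,\dot\sigma)-\eta(\dot\sigma)+\alpha(c)\big)\,ds\ \ge\ u(\sigma(s_1))-u(\sigma(s_0)).
\]
Equality holds for pieces of orbits of the Mather set.
\end{enumerate}
\end{Pro}

Apply (3) to a closed curve $\sigma$ of period $\Theta$ and homology class $a$, for every cohomology class. This gives $\Theta\beta(a/\Theta)\le\int L(\sigma,\dot\sigma)\,ds$. Equivalently,
\begin{equation}\label{eq:beta}
\beta(a/\Theta)-\langle c,a/\Theta\rangle+\alpha(c)\le A_c(\sigma)/\Theta .
\end{equation}

\subsection{Flows on surfaces}\label{sub:flows}
Let $\mu$ be an ergodic $c$-minimizing measure that is not periodic, and let $\Lambda\subset M$ be the projection of its support. By Proposition \ref{pro:mather}(2), the velocities form a Lipschitz vector field on $\Lambda$. We extend it to a Lipschitz field on $M$ and view $\mu$ as an invariant measure of the resulting flow. Almost every orbit is recurrent, not closed, and dense in $\Lambda$. Each single orbit has measure zero.

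We use the following form of the theorems of Poincar\'e--Bendixson and Maier.

\begin{Pro}[{\cite[Chapter 2]{ABZ}}]\label{pro:maier}
For a continuous flow on a closed orientable surface, let $\Lambda$ be the closure of a recurrent orbit that is neither a point nor a closed orbit. If $\Lambda$ contains no fixed point, then $\Lambda$ is a minimal set.
\end{Pro}

Let $J$ be a short compact smooth arc, transverse to the field, whose interior meets $\Lambda$. In a flow box around $J$ we have $\mu=\nu\times ds$, where $\nu$ is a finite measure on $J$ without atoms. Orient $J$, and let $\theta(x)$ be the $\nu$-measure of the part of $J$ before $x$.

Take an orbit segment in $\Lambda$ from $x\in J$ to $y\in J$, close it along $J$, and call its class $a$. For one of the two orientations of $J$, which we adopt,
\begin{equation}\label{eq:flux}
\rho(\mu)\cdot a=\theta(y)-\theta(x).
\end{equation}
Indeed, a $\mu$-typical orbit has asymptotic cycle $\rho(\mu)$ \cite{Sch} and misses the segment. It crosses the subarc between $x$ and $y$ always in the same direction, with frequency equal to the $\nu$-measure of that subarc.

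Call a point of $\Lambda$ in the interior of $J$ \emph{two-sided} if $\Lambda\cap J$ accumulates on it from both sides. If $x$ is two-sided and $y\ne x$, then $\theta(y)\neq\theta(x)$. Only countably many points fail to be two-sided. Hence there is a recurrent, non-closed orbit that meets the interior of $J$, and does so only in two-sided points. Applying \eqref{eq:flux} to one of its returns gives
\begin{equation}\label{eq:nonzero}
\rho(\mu)\ne0 .
\end{equation}

\section{Typical minimizing measures have at most two frequencies}\label{sec:proof}

\subsection{The proof of the main theorems}
Everything follows from a statement about a single class.

\begin{defn}
Let $1<p<2$. A point $c$ is \emph{$p$-regular} for a convex function $\alpha$ if there are $h$ and $C$ such that
\begin{equation}\label{eq:reg}
\alpha(c+\xi)\le\alpha(c)+\langle\xi,h\rangle+C|\xi|^p\qquad\text{for all }|\xi|\le1 .
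\end{equation}
In that case $\alpha$ is differentiable at $c$ and $D\alpha(c)=h$.
\end{defn}

\begin{The}\label{thm:point}
Suppose that $c$ is $p$-regular for some $p\in(5/3,2)$. Then every ergodic $c$-minimizing measure is periodic or toral.
\end{The}

The next lemma takes the place of Aubry's covering lemma in \cite{SX}. It is standard, and we prove it in Appendix \ref{app}.

\begin{Lem}\label{lem:convex}
For a finite convex function on $\R^m$, $m\ge2$, the points that are not $p$-regular form a set of Hausdorff dimension at most $m-2+p$.
\end{Lem}

\begin{proof}[Proof of Theorems \ref{ThmMain} and \ref{ThmDim}]
For each $p\in(5/3,2)$, Theorem \ref{thm:point} shows that no point of $\mathcal E$ is $p$-regular. So $\dim\mathcal E\le2g-2+p$ by Lemma \ref{lem:convex}. Letting $p\downarrow5/3$ gives Theorem \ref{ThmDim}, and hence $\mathcal E$ is null.

If $c\notin\mathcal E$, every $c$-minimizing measure has rotation vector $D\alpha(c)$. Choose an ergodic one. If it is periodic, $D\alpha(c)$ is a multiple of an integral class. If it is toral, $D\alpha(c)$ lies in the image of $H_1(\Sigma,\R)$. That image is a rational plane, because $\Sigma$ has genus one and its boundary circles are null-homologous in $M$.
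\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSing}]
The map $D\alpha$ sends the complement of $\mathcal E$ into countably many planes. Their union is null because $2g>2$. This is the first claim.

For a rational plane $W$, let $E_W$ be the set of differentiability points with $D\alpha\in W$. By Alexandrov's theorem, $D\alpha$ has a derivative $D^2\alpha$ almost everywhere. At a density point of $E_W$ where this derivative exists, its image lies in $W$. The countably many sets $E_W$ cover almost every class, so the rank is at most two almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmStable}]
Since $L$ is homogeneous, $\mathcal E$ is invariant under positive dilations. So the dimension of $\mathcal E\cap S^*$ is at most $\dim\mathcal E-1$.

By homogeneity again, $D^2\alpha$ exists and has rank at most two at almost every $c\in S^*$, and $D^2\alpha(c)\,c=D\alpha(c)$. Thus the Hessian is positive on the radial direction, and this direction is Hessian-orthogonal to the tangent space of $S^*$. On the tangent space the Hessian is a positive multiple of the second fundamental form, which therefore has rank at most one.
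\end{proof}

It remains to prove Theorem \ref{thm:point}. Fix a $p$-regular class $c$ and an ergodic $c$-minimizing measure $\mu$ that is not periodic. Put
\[
h=D\alpha(c)=\rho(\mu),\qquad \lambda=1/p\in(1/2,3/5).
\]
We write $P\lesssim Q$ if $P\le CQ$, where $C$ may depend on $L,c,p,\mu$ and the arc $J$, but not on the scale $d$ or on the chain under consideration.

\subsection{The flatness of the $\beta$-function along cycles}

\subsubsection{The structure of the support}
By \eqref{eq:nonzero}, $h\ne0$. A fixed point in $\Lambda$ would carry a $c$-minimizing measure with rotation vector $0$, whereas $h$ is the only subgradient at $c$. So $\Lambda$ has no fixed point, and it is minimal by Proposition \ref{pro:maier}.

Since $g\ge2$, the vector field vanishes somewhere, so $\Lambda\ne M$. The boundary of $\Lambda$ is then a nonempty closed invariant subset of $\Lambda$, hence all of $\Lambda$. Thus $X=\Lambda\cap J$ is nowhere dense in $J$. We shorten $J$ so that its endpoints are not in $\Lambda$.

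The first return map $T:X\to X$ is a minimal homeomorphism without periodic points. The return time $\tau$ is continuous, so it lies between two positive constants. Let $\kappa(x)\in H_1(M,\Z)$ be the class of the orbit from $x$ to $Tx$, closed along $J$. The function $\kappa$ is locally constant, hence bounded. We measure distances on $J$ by
\[
\varrho(x,y)=(\text{length of the subarc from $x$ to $y$})+|\theta(y)-\theta(x)| .
\]

\begin{defn}
A \emph{$d$-chain} with $n\ge1$ steps is a sequence $x_0,\dots,x_n$ in $X$ with $\varrho(Tx_i,x_{i+1})\le d$ for $0\le i<n$. A \emph{jump} is an index $i$ with $x_{i+1}\neq Tx_i$. The \emph{class} of the chain is $\sum_{i<n}\kappa(x_i)$, and its \emph{period} is $\sum_{i<n}\tau(x_i)$. The chain is a \emph{$d$-cycle} if $x_n=x_0$.
\end{defn}

Every cycle has at least one jump. If $\varrho(T^nx,x)\le d$, then $x,Tx,\dots,T^{n-1}x,x$ is a $d$-cycle with exactly one jump. We call it a \emph{return cycle}.

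For $0<d\le1$, cut $J$ into $\lesssim1/d$ arcs of $\varrho$-diameter at most $d$ with endpoints outside $X$. Their nonempty intersections with $X$ are called \emph{cells}. They are open in $X$, and their number is $N=N(d)\lesssim1/d$. Define
\[
t=t(d)=\min\{n\ge1:\ \varrho(T^nx,x)\le d\text{ for some }x\in X\}.
\]
Any $t$ consecutive points of a $T$-orbit lie in distinct cells. In particular $t\le N$. Also $t(2d)\le t(d)$.

\subsubsection{Idea for proving Theorem \ref{thm:point}}
This paragraph is only a guide. Pretend that $p=2$ and $t\approx1/d$. A cycle with about $1/d$ steps and boundedly many jumps has action about $d^2$. Regularity of $\alpha$ then puts its class within $\sqrt d$ of the line $\R h$. The intersection number of this class with $h$ is smaller still, of order $d$. If $r$ such classes are independent and span a fixed space, their determinant is of order $d^{-1}\cdot d\cdot(\sqrt d)^{r-2}$. For integral classes this forces $r\le2$.

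The difficulty is that $t$ can be far smaller than $1/d$, when $\Lambda$ spirals around a nearly closed orbit. Then many jumps are needed. We shall see that the short return cycle compensates exactly for them.

\subsubsection{The flatness estimate}

\begin{Pro}\label{pro:flat}
There is $d_0\in(0,1]$ with the following property. Let $d\le d_0$, and consider a $d$-cycle with $n$ steps, $k$ jumps, class $a$ and period $\Theta$. Then
\begin{equation}\label{eq:flat}
\beta(a/\Theta)-\langle c,a/\Theta\rangle+\alpha(c)\lesssim kd^2/\Theta .
\end{equation}
Moreover,
\begin{equation}\label{eq:three}
|a|\lesssim n,\qquad |h\cdot a|\le kd,\qquad |a-\Theta h|\lesssim(kd^2)^{1-\lambda}n^{\lambda}.
\end{equation}
\end{Pro}

\begin{proof}
We first estimate one junction. Fix $s_0>0$ smaller than every return time, and so small that orbit segments of duration $2s_0$ lie well inside the charts of a fixed finite atlas. Let $\sigma$ be an orbit in $\Lambda$ with $\sigma(0)=y\in X$, and let $y'\in X$ satisfy $\varrho(y,y')\le d$. In a chart, put
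\[
\sigma'(s)=\sigma(s)+(1-|s|/s_0)(y'-y),\qquad |s|\le s_0 .
\]
This is a variation of an extremal with fixed endpoints, of size $O(d)$ in position and velocity. The first variation vanishes and $L$ is $C^2$. So by Proposition \ref{pro:mather}(3),
\[
A_c(\sigma')\le A_c(\sigma|_{[-s_0,s_0]})+O(d^2)=u(\sigma(s_0))-u(\sigma(-s_0))+O(d^2).
\]
The same proposition gives $A_c(\sigma'|_{[0,s_0]})\ge u(\sigma(s_0))-u(y')$. Subtracting,
\begin{equation}\label{eq:junction}
A_c(\sigma'|_{[-s_0,0]})\le u(y')-u(\sigma(-s_0))+O(d^2).
\end{equation}

Now follow the orbit from $x_i$ to $Tx_i$ for each $i$. At each jump, replace the last $s_0$ units of time by $\sigma'|_{[-s_0,0]}$, with $y=Tx_i$ and $y'=x_{i+1}$. We obtain a closed curve of period $\Theta$. For small $d$, the modified piece is homotopic to the original piece followed by a subarc of $J$, so the curve has class $a$. The values of $u$ telescope, and by \eqref{eq:junction} the total action $A_c$ is $\lesssim kd^2$. Then \eqref{eq:beta} gives \eqref{eq:flat}.

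The first bound in \eqref{eq:three} holds because $\kappa$ is bounded. For the second, \eqref{eq:flux} gives
\[
h\cdot a=\sum_{i<n}\big(\theta(Tx_i)-\theta(x_i)\big)=\sum_{i<n}\big(\theta(Tx_i)-\theta(x_{i+1})\big).
\]
Only the jumps contribute to the last sum, each by at most $d$.

For the third, combine $\beta(a/\Theta)\ge\langle c+\xi,a/\Theta\rangle-\alpha(c+\xi)$ with \eqref{eq:reg} and \eqref{eq:flat}. Since $\Theta\lesssim n$, we get
\[
\langle\xi,a-\Theta h\rangle\lesssim kd^2+n|\xi|^p\qquad(|\xi|\le1).
\]
Take $\xi$ in the direction of $a-\Theta h$, with $|\xi|=(kd^2/n)^\lambda\le1$.
\end{proof}

\subsubsection{Concatenation with few jumps}

\begin{Lem}\label{lem:connect}
Any $x\in X$ can be joined to any $y\in X$ by a $d$-chain with at most $2N$ steps and at most $2N/t$ jumps.
\end{Lem}

\begin{proof}
Put $z_i=T^ix$. By minimality, choose $m\ge1$ such that $z_m$ lies in the cell of $y$. We select a list of indices, starting from the list $(0)$ and from $i=1$.

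As long as $i+t-1\le m$, perform the following round. The points $z_i,\dots,z_{i+t-1}$ lie in $t$ distinct cells, whose union we call $B$. Let $j\le m$ be the largest index with $z_j\in B$. Let $l\in[i,i+t-1]$ be the index for which $z_l$ and $z_j$ share a cell. Append $i,\dots,l-1,j$ to the list (only $j$ if $l=i$), and replace $i$ by $j+1$.

When the rounds stop, append the remaining indices $i,\dots,m$, of which there are fewer than $t$. The list ends with $m$. Take the corresponding points $z_i$, and replace the last one by $y$. Each point after the first lies in the same cell as the $T$-image of its predecessor. So we have a $d$-chain from $x$ to $y$.

After a round, no later $z_i$ with $i\le m$ lies in $B$. Hence the sets $B$ of different rounds are disjoint, and there are at most $N/t$ rounds. Each round adds at most $t$ steps and one jump. The end adds fewer than $t$ steps and at most one jump. Since $t\le N$, the bounds follow.
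\end{proof}

Let $V_d\subset H_1(M,\R)$ be the span of the classes of all $d$-cycles. Call a $d$-cycle \emph{economical} if it has at most $5N$ steps and at most $5N/t$ jumps.

\begin{Lem}\label{lem:span}
The classes of economical $d$-cycles span $V_d$.
\end{Lem}

\begin{proof}
Fix $o\in X$. For each $x\in X$, choose chains from $o$ to $x$ and from $x$ to $o$ as in Lemma \ref{lem:connect}. Call their classes $P(x)$ and $Q(x)$. Given a $d$-cycle $x_0,\dots,x_n$, the classes
\[
P(x_i)+\kappa(x_i)+Q(x_{i+1})\qquad\text{and}\qquad P(x_i)+Q(x_i)
\]
belong to economical cycles. Summing their differences over $0\le i<n$ gives $\sum_{i<n}\kappa(x_i)$.
\end{proof}

\subsection{Counting the frequencies}
The spaces $V_d$ decrease as $d\downarrow0$. So there are a subspace $V$ and $d_1\le d_0/2$ such that $V_d=V$ for all $d\le d_1$. The space $V$ is spanned by integral classes.

\begin{Lem}\label{lem:irr}
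We have $h\in V$, and the linear form $a\mapsto h\cdot a$ does not vanish on $V$. The line $\R h$ contains no nonzero integral class.
\end{Lem}

\begin{proof}
Choose $x\in X$ whose $T$-orbit consists of two-sided points. For $d\le d_1$, two of the points $x,Tx,\dots,T^Nx$ share a cell. They give a return cycle with at most $N$ steps. Its class $a\in V$ satisfies $h\cdot a\ne0$ by \eqref{eq:flux}. By \eqref{eq:three},
\begin{equation}\label{eq:return}
|a-\Theta h|\lesssim d^{2-2\lambda}N^\lambda\lesssim d^{2-3\lambda},
\end{equation}
which tends to $0$ with $d$. As $\Theta$ is bounded below, $a/\Theta\to h$, so $h\in V$.

Since $h\cdot h=0$, these integral classes do not lie on $\R h$. Yet their distance to $\R h$ tends to zero. This is impossible for a rational line.
\end{proof}

For each $d\le d_0$, fix a return cycle at scale $d$ with exactly $t(d)$ steps, and call its class $a(d)$.

\begin{Lem}\label{lem:scales}
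There are arbitrarily small $d$ with $a(d)\neq0$ and
\begin{equation}\label{eq:scales}
t(d)\gtrsim d^{-(2-2\lambda)/(1+\lambda)} .
\end{equation}
\end{Lem}

\begin{proof}
The estimate \eqref{eq:return} applies to $a(d)$. So $a(d)\ne0$ for small $d$, and its direction tends to that of $h$. The line $\R h$ is not rational, so the classes $a(2^{-j})$ are not eventually all parallel. Hence there are arbitrarily small $d$ for which $a=a(d)$ and $a'=a(2d)$ are linearly independent. Both are integral, so $|a\wedge a'|\ge1$.

Both cycles have one jump and at most $t=t(d)$ steps. By \eqref{eq:three}, both classes have norm $\lesssim t$ and lie within $\lesssim d^{2-2\lambda}t^\lambda$ of $\R h$. Therefore $1\le|a\wedge a'|\lesssim t^{1+\lambda}d^{2-2\lambda}$, which is \eqref{eq:scales}.
\end{proof}

\begin{Pro}\label{pro:rank}
The space $V$ has dimension two, and the intersection form is nondegenerate on it.
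\end{Pro}

\begin{proof}
Let $r=\dim V$. By Lemma \ref{lem:irr}, $r\ge2$, and we can fix linear coordinates $y_0,\dots,y_{r-1}$ on $V$ with
\[
y_0(h)=1,\qquad y_1(a)=h\cdot a,\qquad y_j(h)=0\quad(1\le j<r).
\]
The integral classes form a lattice in $V$. So there is $\delta>0$ such that any $r$ independent integral classes in $V$ have determinant at least $\delta$ in absolute value, in these coordinates.

Take $d\le d_1$ as in Lemma \ref{lem:scales}. Write $t=t(d)$ and
\[
\varepsilon=d^{1-2\lambda}t^{\lambda-1}.
\]
By Lemma \ref{lem:span}, we can complete $a=a(d)$ to a basis of $V$ with $r-1$ classes $b$ of economical $d$-cycles. For these cycles $n\lesssim1/d$ and $k\lesssim1/(td)$. For the cycle of $a$ we have $n=t$ and $k=1$. So \eqref{eq:three} gives, for $2\le j<r$,
\begin{align*}
|y_0(b)|&\lesssim1/d, & |y_1(b)|&\lesssim1/t, & |y_j(b)|&\lesssim(d/t)^{1-\lambda}d^{-\lambda}=\varepsilon,\\
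|y_0(a)|&\lesssim t, & |y_1(a)|&\lesssim d, & |y_j(a)|&\lesssim d^{2-2\lambda}t^\lambda=td\,\varepsilon .
\end{align*}
Each bound for $a$ is $td$ times the corresponding bound for $b$. Expanding the determinant of the basis, we find
\[
\delta\lesssim td\cdot\frac1d\cdot\frac1t\cdot\varepsilon^{r-2}=\varepsilon^{r-2}.
\]
On the other hand, \eqref{eq:scales} gives
\[
\varepsilon\lesssim d^{\,1-2\lambda+2(1-\lambda)^2/(1+\lambda)}=d^{\,(3-5\lambda)/(1+\lambda)} .
\]
This tends to $0$ with $d$ because $\lambda<3/5$. Hence $r=2$.

A skew form on a plane is either zero or nondegenerate. It is not zero here, by Lemma \ref{lem:irr}.
\end{proof}

\subsection{The supporting subsurface}

\begin{proof}[Proof of Theorem \ref{thm:point}]
Choose a subarc $J'\subset J$ of $\varrho$-diameter at most $d_1$ that meets $X$ and has its endpoints outside $X$. Every point of $X'=X\cap J'$ makes its first return to $J'$ in the interior of $J'$. So the first return map of the extended flow is defined and continuous near $X'$. The set $X'$ is compact and nowhere dense. It is therefore covered by the interiors of finitely many disjoint closed subarcs $J_1,\dots,J_m\subset J'$, each meeting $X'$, on which this map is defined and continuous.

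The orbits that start in $J_i$ sweep out a band before returning to $J'$. These bands are disjoint away from $J'$. Let $\Sigma$ be their union with a thin flow box around $J'$. Then $\Sigma$ is a disc with $m$ bands attached, and it contains $\Lambda$ in its interior.

The group $H_1(\Sigma,\R)$ is generated by one first return loop in each band, which we may start in $X'$. The class of such a loop in $M$ is the class of a return cycle at scale $d_1$. So the map $\iota:H_1(\Sigma,\R)\to H_1(M,\R)$ takes values in $V$. Its image contains $h$, since $\Lambda\subset\Sigma$. It also contains a class $a$ with $h\cdot a\ne0$, namely the return loop of a two-sided point of $X'$. Hence the image is $V$.

The map $\iota$ preserves intersection numbers. By Proposition \ref{pro:rank}, the intersection form of $\Sigma$ has rank two and its radical is $\ker\iota$. The rank is twice the genus, so $\Sigma$ has genus one. The boundary circles lie in the radical, so they are null-homologous in $M$ and separate it. As $\Lambda$ is minimal, $\mu$ is toral.
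\end{proof}

\section{The limits of the result}\label{sec:limits}

\subsection{An exceptional set is needed}
Let $Y$ be a smooth vector field on $M$ that preserves an ergodic area form whose asymptotic cycle has $2g$ rationally independent coordinates. Such a field is obtained by slowing down a suitable translation flow at its cone points. For $L=\frac12|v-Y|^2$, the lift of the normalized area to the graph of $Y$ is an ergodic $0$-minimizing measure. It is neither periodic nor toral.

\subsection{The toral alternative}
On a flat torus, $D\alpha$ is a linear isomorphism and almost every class carries irrational motion. So Theorem \ref{ThmSing} fails for $g=1$, and the bound of two frequencies cannot be lowered for surfaces in general.

We have not proved that almost every class is periodic when $g\ge2$. Our theorems reduce that problem to Denjoy sets in a subsurface of genus one, and they leave open whether such sets can occur for a set of classes of positive measure. We also do not claim that the constant $1/3$ in Theorem \ref{ThmDim} is optimal.

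\appendix
\section{Regular points of convex functions}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:convex}]
Let $\alpha$ be convex on $\R^m$. Its distributional Laplacian is a locally finite positive measure $\omega$. Put $s=m-2+p$. The set of points $c$ with
\[
\limsup_{r\to0}\,r^{-s}\omega(B(c,r))=\infty
\]
has zero $s$-dimensional Hausdorff measure \cite[Theorem 6.9]{Mattila}. We show that every other point $c$ is $p$-regular.

At such a point, $\omega(B(c,r))\le Kr^s$ for some $K$ and all $r\le2$. Let $h$ be a subgradient at $c$, and put
\[
f(\xi)=\alpha(c+\xi)-\alpha(c)-\langle\xi,h\rangle\ge0 .
\]
By Green's formula, the mean of $f$ on the sphere of radius $r\le2$ about $0$ is a constant depending on $m$ times
\[
\int_0^r\frac{\omega(B(c,z))}{z^{m-1}}\,dz\le\frac Kp\,r^p .
\]
So the mean of $f$ on $B(0,r)$ is $O(r^p)$. Now let $|\xi|=r\le1$. By convexity, $f(\xi)$ is at most the mean of $f$ on $B(\xi,r)$. Since $f\ge0$, this is at most $2^m$ times its mean on $B(0,2r)$. Hence $f(\xi)=O(|\xi|^p)$, which is \eqref{eq:reg}.
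\end{proof}

\end{document}
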